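\documentclass{amsproc}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\complex{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\BB{\mathcal{B}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\GG{\mathcal{G}}
\def\LL{\mathcal{L}}
\def\MM{\mathcal{M}}
\def\PP{\mathcal{P}}
\def\UU{\mathcal{U}}
\def\tr{\mathrm{tr}}
\def\Tr{\mathrm{Tr}}
\def\id{\mathrm{Id}}
\def\supp{\mathrm{supp}}
\def\vol{\mathrm{vol}}
\def\rad{\mathrm{rad}}
\def\ress{\rho_{\mathrm{ess}}}
\def\uQ{\underline{Q}}

\begin{document}

\title[Optimal radii for determinants and spectrum]{Optimal radii for dynamical determinants\\ and spectrum of hyperbolic diffeomorphisms}
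\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C30, 37D20}

\begin{abstract}
For a $C^r$ hyperbolic diffeomorphism and a $C^{r-1}$ weight, Baladi and Tsujii described the spectrum of the transfer operator outside the disc of Kitaev's radius $Q_{r-1}$, and matched it with the zeroes of the dynamical determinant. They expected that $Q_{r-1}$ can be lowered in dimension $d\ge3$, but not on surfaces. We prove both statements. For $d\ge 3$ we give a new bound for a class of horseshoes. On open sets of maps and weights where $Q_{r-1}$ is close to $1$, it yields an arbitrarily small essential spectral radius and an arbitrarily large disc for the determinant. On surfaces, for every map and a generic weight, and also for a generic map and the constant weight, no Banach space improves on $Q_{r-1}$, and the circle of radius $1/Q_{r-1}$ is a natural boundary of the determinant. This follows from a generic lower bound valid in all dimensions.
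\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical perspective}

How far a dynamical determinant can be continued depends on the smoothness of the dynamics. For a $C^r$ hyperbolic diffeomorphism with a $C^{r-1}$ weight, Kitaev \cite{Ki} continued it to a disc of explicit radius $1/Q_{r-1}$. Liverani \cite{Li} and Liverani and Tsujii \cite{LT} identified its zeroes in smaller discs with inverse eigenvalues of the transfer operator. Baladi and Tsujii \cite{BT} did so in all of Kitaev's disc, using Banach spaces on which the bound for the essential spectral radius approaches $Q_{r-1}$ (see also \cite{Ba}). In \cite[Appendix A]{BT} they asked whether some space containing the $C^{r-1}$ functions does better. They expected that this can happen in dimension $d\ge3$, but not for $d=2$. The present paper confirms this expectation, for the spectrum and also for the determinant.

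\smallskip
{\bf Finding obstructions}

For expanding maps, Gundlach and Latushkin \cite{GL} computed the essential spectral radius on the particular space $C^{r-1}$. Lower bounds valid for large classes of spaces are known when the map or the observables are discontinuous \cite{BCC,BS}. For smooth hyperbolic maps, the closest earlier work is that of J\'ez\'equel \cite{Je}. He transplanted symbolic examples, of the kind found in \cite{PP}, to a horseshoe. This gives specially designed weights with explicit determinants, which he used to examine the sharpness of \cite[Theorem 1.5]{BT}. As he notes, these examples are not Anosov and their weights are not the natural ones.

Our argument needs no explicit determinant, and it applies to every infinite basic set. We make a small perturbation which changes the $n$-th trace as much as possible and changes no earlier trace. The Schwarz lemma and Baire's theorem turn this into an obstruction to continuation. The same is then done for correlations.

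\smallskip
{\bf Going beyond Kitaev's radius}

The gain from smoothness in $Q_{r-1}$ is computed along the least expanded direction of each orbit. When the unstable dimension is at least two, that direction can vary from one inverse branch to another, and the branches become almost orthogonal in a Sobolev space. For endomorphisms this mechanism is due to Avila, Gou\"ezel and Tsujii \cite{AGT} and to Tsujii \cite{Ts}; our number $\tau$ below is a weighted form of the quantity in \cite{Ts}. We carry it over to diffeomorphisms by a norm which compares nearby leaves, as in \cite{DL}, together with a telescoping sum over the stable scales. To reach the determinant we smooth the kernel, following \cite{Li}.

\subsection{Main results}

Let $X$ be a compact $d$-dimensional Riemannian manifold, let $r>1$, and put $\alpha=r-1$. Let $T$ be a $C^r$ diffeomorphism of $X$ with a basic set $\Lambda$ (hyperbolic, isolated and transitive) and a compact isolating neighbourhood $V$. We assume that $\Lambda$ is infinite. Write $C^{\alpha}(V)$ for the $C^\alpha$ functions supported in the interior of $V$. For $g\in C^\alpha(V)$, set $\LL u=g\cdot u\circ T$, $g^{(n)}=\prod_{j=0}^{n-1}g\circ T^j$, and
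\[
\tr_n=\sum_{T^nx=x}\frac{g^{(n)}(x)}{|\det(\id-DT^n(x))|}\,,\qquad
d_\LL(z)=\exp\Bigl(-\sum_{n\ge1}\frac{z^n}{n}\tr_n\Bigr).
\]
Let $J_n=|\det DT^n|_{E^u}|$. For an ergodic probability measure $\mu$ on $\Lambda$, put
\[
F(\mu)=h_\mu+\int\log(|g|/J_1)\,d\mu .
\]
Let $\chi^+_{\min}(\mu)\le\chi^+_{\max}(\mu)$ be the extreme positive Lyapunov exponents, and let $\chi^-_{\min}(\mu)\le\chi^-_{\max}(\mu)$ be the extreme moduli of the negative ones. Set $Q^{0,0}=\exp\sup_\mu F(\mu)$ and, with $p,s\ge0$,
\begin{align*}
Q_{r-1}&=\exp\min_{p+s=\alpha}\ \sup_\mu\bigl\{F(\mu)-\min\{p\chi^-_{\min}(\mu),\,s\chi^+_{\min}(\mu)\}\bigr\},\\
\uQ_{r-1}&=\exp\min_{p+s=\alpha}\ \sup_\mu\bigl\{F(\mu)-\min\{p\chi^-_{\max}(\mu),\,s\chi^+_{\max}(\mu)\}\bigr\}.
\end{align*}
The first is the number of \cite{BT}. We call $\Lambda$ \emph{conformal} if $\chi^\pm_{\min}(\mu)=\chi^\pm_{\max}(\mu)$ for all $\mu$. Then $\uQ_{r-1}=Q_{r-1}$. This is always the case if $d=2$.

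A Banach space is \emph{admissible} if it embeds continuously in the distributions on $X$, contains $C^\alpha(V)$, and carries a bounded extension of $\LL$. Let $\ress=\ress(T,g)$ be the infimum of the essential spectral radii of $\LL$ over all admissible spaces. By \cite[Theorems 1.1 and 1.5]{BT},
\begin{equation}\label{BT}
\ress\le Q_{r-1},\quad\text{and $d_\LL$ is holomorphic in } \{|z|<1/Q_{r-1}\}.
\end{equation}

Fix a compact neighbourhood $K$ of $\Lambda$ in the interior of $V$. Let $\GG$ be the Banach space of $C^\alpha$ functions supported in $K$, with either real or complex values. For a simply connected domain $\Omega\ni0$ in $\complex$, let $\rad(\Omega)$ be its conformal radius at $0$.

\begin{theorem}\label{thmA}
For every $T$ and $\Lambda$ as above, and every $g$ in a residual subset of $\GG$, we have $\uQ_{r-1}>0$ and:

\noindent{\rm (1)} If $d_\LL$ extends meromorphically to a simply connected domain $\Omega\ni 0$, then $\rad(\Omega)\le1/\uQ_{r-1}$.

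\noindent{\rm (2)} $\uQ_{r-1}\le\ress\le Q_{r-1}$.

\noindent In particular, if $\Lambda$ is conformal, then $\ress=Q_{r-1}$, and $d_\LL$ has no meromorphic continuation across any point of the circle $|z|=1/Q_{r-1}$.
\end{theorem}

Some genericity is needed, since $d_\LL$ is entire when $T$ and $g$ are $C^\infty$. One may also fix the weight and vary the map.

\begin{theorem}\label{thmB}
Let $d=2$ and let $g\in C^\alpha(V)$ be equal to $1$ on $K$. Let $\UU$ be a small $C^r$ neighbourhood of $T$. For every map in a residual subset of $\UU$, we have $\ress=Q_{r-1}$, and $d_\LL$ has no meromorphic continuation across any point of $|z|=1/Q_{r-1}$.
\end{theorem}

This applies to $\LL u=u\circ T$ for a generic $C^r$ Anosov diffeomorphism of the two-torus.

We turn to the improvement of (\ref{BT}). Let $0<\beta<1$ with $\beta\le\alpha$. Put $D^s=[-1,1]^{d-k}$, $D^u=[-1,1]^k$ and $R=D^s\times D^u$.

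\begin{definition}
The map $T|_V$ is a $C^{1+\beta}$ \emph{fibred horseshoe} if, in a $C^{1+\beta}$ chart containing $R$, we have $V=\bigcup_{i=1}^ND^s\times h_i(D^u)$ and
\[
T(x,h_i(y))=(\sigma_i(x,y),y)\qquad\text{for }(x,y)\in R.
\]
Here $h_i:D^u\to\mathrm{int}\,D^u$ are $C^{1+\beta}$ embeddings with disjoint images and $\|Dh_i\|<1$, and $\sigma_i:R\to\mathrm{int}\,D^s$ are $C^{1+\beta}$ maps with $\|\partial_x\sigma_i\|<1$.
\end{definition}

For a word $w=w_1\cdots w_n$, put $h_w=h_{w_1}\circ\dots\circ h_{w_n}$ and $V_w=D^s\times h_w(D^u)$. Define $\sigma_w$ by $T^n(x,h_w(y))=(\sigma_w(x,y),y)$. Set
\[
\gamma_w=\sup_{V_w}|g^{(n)}|,\qquad j_w=\sup|\det Dh_w|,\qquad\lambda_w=\sup\|\partial_x\sigma_w\|.
\]
For $p,s>0$, writing $A^{-tr}$ for the inverse of the transpose of $A$, let
\[
\kappa_n^2=\sum_{|w|=n}\gamma_w^2\,j_w\,\lambda_w^{2p},\qquad
\tau_n^2=\sup_{y\in D^u,\ |\xi|=1}\ \sum_{|w|=n}\frac{\gamma_w^2\,j_w}{|Dh_w(y)^{-tr}\xi|^{2s}}\,.
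\]
Both sequences are submultiplicative. Put $\kappa=\inf_n\kappa_n^{1/n}$ and $\tau=\inf_n\tau_n^{1/n}$. The gain comes from taking the supremum over directions outside the sum over branches.

\begin{theorem}\label{thmC}
Let $T|_V$ be a $C^{1+\beta}$ fibred horseshoe, let $g\in C^\alpha(V)$, and let $p,s>0$ satisfy $p+s<\beta$. Put $\rho_*=\max\{\kappa,\tau\}$ and $\vartheta=\beta/(d+2\beta)$.

\noindent{\rm (1)} There is an admissible space $\BB$ on which the essential spectral radius of $\LL$ is at most $\rho_*$.

\noindent{\rm (2)} If $\rho_*<Q^{0,0}$, then $d_\LL$ extends holomorphically to the disc of radius $(Q^{0,0})^{\vartheta-1}\rho_*^{-\vartheta}$. Its zeroes there are the inverse eigenvalues of $\LL$ on $\BB$, with order equal to algebraic multiplicity.
\end{theorem}

On open sets of systems this improves (\ref{BT}) by an arbitrarily large factor.

\begin{theorem}\label{thmD}
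Let $d\ge3$, $r>1$ and $\epsilon>0$. There are sets $K\subset V\subset X$ as above, a nonempty open set of $C^{\max\{r,3\}}$ diffeomorphisms with a basic set isolated by $V$, and a nonempty open subset of $\GG$, such that for all $T$ and $g$ in these sets:

\noindent{\rm (1)} $Q_{r-1}>1-\epsilon$.

\noindent{\rm (2)} The essential spectral radius of $\LL$ on some admissible space is less than $\epsilon$. The function $d_\LL$ is holomorphic in $\{|z|<1/\epsilon\}$, and its zeroes there are the inverse eigenvalues, with multiplicity.

\noindent{\rm (3)} If $r\le3/2$, then $\ress\le(1+\epsilon)\uQ_{r-1}$.
\end{theorem}

\begin{remark}
By (3) and Theorem~\ref{thmA}, for $r\le 3/2$ the bound of Theorem~\ref{thmC}(1) is optimal for generic weights in these sets, up to the factor $1+\epsilon$. Hence neither inequality in Theorem~\ref{thmA}(2) can be improved in general. We do not determine $\ress$ for all non-conformal basic sets, and $\rho_*$ is not always smaller than $Q_{r-1}$.
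\end{remark}

Section~\ref{sec:baire} gives a criterion for non-continuation, which Section~\ref{sec:lower} uses to prove Theorems~\ref{thmA} and~\ref{thmB}. Sections~\ref{sec:space} and~\ref{sec:det} prove Theorem~\ref{thmC}, and Section~\ref{sec:ex} proves Theorem~\ref{thmD}. Appendix~\ref{app} shows that for $d\ge3$ the determinant need not extend to the disc of radius $1/\ress$. In particular one cannot take $\vartheta=1$ in Theorem~\ref{thmC}.

\section{A criterion for non-continuation}\label{sec:baire}

For $\varphi\in C^\infty$ supported in $K$, put $c_n(\varphi)=\int\varphi\cdot\LL^n\varphi\,dx$. Let $\PP$ be a completely metrizable space of pairs $(T,g)$ on which every $\tr_n$ and every $c_n(\varphi)$ is continuous.

Call $\rho>0$ a \emph{trace rate} at a point of $\PP$ if each neighbourhood of that point contains, for infinitely many $n$, two pairs whose numbers $\tr_m$ agree for $m<n$ and differ by at least $\rho^n$ for $m=n$. Call $\rho$ a \emph{correlation rate} if for each neighbourhood there is a $\varphi$ such that the same holds for the numbers $c_m(\varphi)$.

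\begin{lemma}\label{baire}
At every point of a residual subset of $\PP$:

\noindent{\rm (1)} if $d_\LL$ extends meromorphically to a simply connected $\Omega\ni0$, every trace rate is at most $1/\rad(\Omega)$;

\noindent{\rm (2)} every correlation rate is at most $\ress$.
\end{lemma}

\begin{proof}
Let $M$ be an integer and $\Omega_0\ni0$ the interior of a simple polygon with rational vertices. Let $E(\Omega_0,M)$ be the set of pairs such that $h\,d_\LL=f$ as power series, for some holomorphic $f,h$ on $\Omega_0$ bounded by $M$, with $h(0)=1$.

For rational $\rho'>0$, let $E'(\rho',M)$ be the set of pairs for which there is a polynomial $h$, with $h(0)=1$ and with degree and coefficients bounded by $M$, such that for every $\varphi$ the series $h(z)\sum_nc_n(\varphi)z^n$ converges in $|z|<1/\rho'$ and is bounded there by $M\|\varphi\|_{C^M}^2$.

These countably many sets are closed, by Montel's theorem. We take the complement of the union of their boundaries. A point of this residual set is interior to each of the sets that contains it.

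(1) Choose $\Omega_0\Subset\Omega$ with $\rad(\Omega_0)$ close to $\rad(\Omega)$. Our point is interior to some $E(\Omega_0,M)$. Take two pairs in that set whose traces first differ at order $n$, by $\Delta$. Then
\[
f_1h_2-f_2h_1=h_1h_2\,(d_{\LL_1}-d_{\LL_2})=-\frac\Delta n z^n+O(z^{n+1}).
\]
Composing with the Riemann map of $\Omega_0$ and applying Cauchy's estimate, we get $|\Delta|\le2M^2n\,\rad(\Omega_0)^{-n}$.

(2) Let $\rho'>\ress$ be rational, and take an admissible $\BB$ with essential spectral radius less than $\rho'$. For some polynomial $h$ with $h(0)=1$, the operator $h(z)(\id-z\LL)^{-1}$ is holomorphic and bounded in $|z|<1/\rho'$. For large $M$, the closed graph theorem gives $\|\varphi\|_\BB\le M\|\varphi\|_{C^M}$. The Banach--Steinhaus theorem gives $|\langle u,\varphi\rangle|\le M\|u\|_\BB\|\varphi\|_{C^M}$. So our point is interior to some $E'(\rho',M')$. As in (1), if the numbers $c_m(\varphi)$ of two pairs in that set first differ at order $n$, they differ by at most $C(\varphi,M',\rho')\,\rho'^{\,n}$.
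\end{proof}

\section{Lower bounds: Proof of Theorems~\ref{thmA} and~\ref{thmB}}\label{sec:lower}

\subsection{Periodic orbits with a single return}

Given $\epsilon>0$, $n=a+b$ and $x\in\Lambda$, let
\[
B_x=\{y\in X\mid d(T^jy,T^jx)\le e^{-\epsilon n}\text{ for }-a\le j\le b\},
\]
and define $B'_x$ in the same way with $2e^{-\epsilon n}$. We construct many periodic orbits which follow one measure in the past and another in the future, and which visit a fixed ball only once per period.

\begin{proposition}\label{marker}
Let $\mu,\nu$ be ergodic, and put $\chi^-=\chi^-_{\max}(\mu)$, $\chi^+=\chi^+_{\max}(\nu)$. Let $\EE$ be a finite set of continuous functions on $\Lambda$, and let $0<\epsilon<h_{top}(T|_\Lambda)$. There is a closed ball $U\subset K$, centred at a point $o\in\Lambda$, with the following property.

For each neighbourhood $U_0\subset U$ of $o$ there is $C$ such that, for infinitely many $n$, we can write $n=a+b$ with $|a\chi^--b\chi^+|\le C$ and find a set $P\subset\Lambda$ of fixed points of $T^n$ satisfying, for all $x,x'\in P$:
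\begin{itemize}
\item[(a)] $\#P\ge C^{-1}e^{ah_\mu+bh_\nu-\epsilon n}$.
\item[(b)] For $u\in\EE$, the sum $\sum_{i=0}^{j-1}u(T^ix)$ is within $\epsilon j+C$ of $j\int u\,d\nu$ if $0\le j\le b$, and $\sum_{i=1}^{j}u(T^{-i}x)$ is within $\epsilon j+C$ of $j\int u\,d\mu$ if $0\le j\le a$.
\item[(c)] $T^{-a}B'_x\cup T^bB'_x\subset U_0$, and $T^jB'_x\cap U=\emptyset$ for $-a<j<b$.
\item[(d)] If $0\le i<n$ and $T^iB'_x$ meets $B'_{x'}$, then $i=0$ and $x=x'$. The only point of $B'_x\cap\Lambda$ of period at most $n$ is $x$.
\item[(e)] $B'_x$ contains the $2\varrho$-neighbourhood of $B_x$, where $\varrho=e^{-a\chi^--5\epsilon n}$.
\item[(f)] $\vol(T^{-a}B_x)\ge e^{-(d+2)\epsilon n}/J_n(x)$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $l$ so that the functions $u_\pm=l^{-1}\log\|DT^{\pm l}\|$ satisfy $\int u_+d\nu\le\chi^++\epsilon$ and $\int u_-d\mu\le\chi^-+\epsilon$. Add them to $\EE$. By \cite{Bo}, $T|_\Lambda$ is a factor of a transitive subshift of finite type $\Sigma$ through a continuous map $\pi$ whose fibres have bounded cardinality. A \emph{loop} is an admissible word that starts with the symbol $1$ and can be followed by $1$. Loops can be concatenated freely.

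Lift $\mu$ to an ergodic measure on $\Sigma$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, for large $m$ at least $\frac12e^{m(h_\mu-\epsilon/3)}$ cylinders of length $m$ contain a point whose time averages of all $u\in\EE$ are within $\epsilon/3$ of $\int u\,d\mu$. Complete these words to loops by prefixes and suffixes of bounded length, and keep those with the most frequent prefix and suffix. Do the same for $\nu$. Concatenating, and then discarding words, we obtain sets $\cA_\mu$, $\cA_\nu$ of loops of a common, arbitrarily large length $\ell$, with
\[
\#\cA_\mu=\lceil e^{\ell(h_\mu-\epsilon)}\rceil,\qquad\#\cA_\nu=\lceil e^{\ell(h_\nu-\epsilon)}\rceil.
\]
By uniform continuity, the time averages on their cylinders are within $\epsilon$ of the respective integrals.

Let $\Sigma_1$ be the subshift generated by concatenations of words of $\cA_\mu\cup\cA_\nu$. For large $\ell$ its entropy is less than $h_{top}(T|_\Lambda)$. Hence $\Lambda_1=\pi(\Sigma_1)$ is a proper compact invariant subset of $\Lambda$. Fix $A\in\cA_\mu$. Since $\pi^{-1}(\Lambda\setminus\Lambda_1)$ is open, it contains a sequence $\omega=\cdots AAZAA\cdots$, where $Z$ is a loop covering the position $0$. Put $o=\pi(\omega)$. The orbit of $o$ converges to $\Lambda_1$ in both directions. So $Y=\Lambda_1\cup\{T^jo\mid j\ne0\}$ is compact and does not contain $o$. Take $U$ disjoint from $Y$.

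Fix a large integer $L$. Consider the periodic sequences obtained by repeating
\[
A^LZA^L\,W_1\cdots W_i\,W'_1\cdots W'_{i'},\qquad W_j\in\cA_\mu,\quad W'_j\in\cA_\nu,\quad i'=\lfloor i\chi^-/\chi^+\rfloor,
\]
with position $0$ at the start of $W'_1$. Let $n$ be the length of this word and $P$ the image of these sequences under $\pi$. Let $-a$ and $b$ be the positions of the marked letter of $Z$ just before and just after $0$. Then (a) and (b) hold.

Any window of length $L\ell$ in such a sequence either lies in the displayed block $A^LZA^L$ or is a word of $\Sigma_1$. So, as $L\to\infty$, the point $T^{-a}x=T^bx$ tends to $o$, and the points $T^jx$ with $-a<j<b$ approach $Y$, uniformly in $i$ and $x$. For a fixed large $L$ and all large $i$, this gives (c).

If $T^iB'_x$ meets $B'_{x'}$, then $T^{i-a}B'_x$ meets $U$. By (c) this is impossible for $0<i<n$. In particular $B'_x$ contains no point of period less than $n$. The rest of (d) follows from expansiveness.

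By submultiplicativity, $\log\|DT^j(y)\|\le\sum_{i<j}u_+(T^iy)+C$ on $X$. Suppose that the first $j\le b$ points of the orbit of $y$ are $2e^{-\epsilon n}$-close to those of $x$. Then (b) and uniform continuity give $\|DT^j(y)\|\le Ce^{j(\chi^++3\epsilon)}$. By induction on $j\le b$, a path of length $2\varrho$ starting in $B_x$ has $j$-th image of length at most $Ce^{-2\epsilon n}\le e^{-\epsilon n}$. The same argument works in the past, and (e) follows.

For (f), foliate the ball of radius $ce^{-\epsilon n}$ about $T^{-a}x$, with $c$ small, by discs parallel to $E^u(T^{-a}x)$ in a chart. Apply the graph transform along the orbit of $x$. Each disc passing within $\frac c2e^{-\epsilon n}$ of the centre contains a piece, lying in $T^{-a}B_x$, whose $n$-th image is a disc of radius comparable to $e^{-\epsilon n}$. The tangent spaces of the iterates stay arbitrarily close to $E^u$ as $n\to\infty$. So the Jacobian of $T^n$ on this piece is at most $e^{\epsilon n}J_n(x)$, and Fubini's theorem gives (f).
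\end{proof}

By mollification, choose smooth functions $\theta_x:X\to[0,1]$, equal to $1$ on $B_x$ and supported in its $\varrho$-neighbourhood, with $|D^j\theta_x|\le C_j\varrho^{-j}$. Their supports are disjoint by (d) and (e). So, by interpolation,
\begin{equation}\label{bump}
\Bigl\|\varrho^{t}\sum_{x\in P}\zeta_x\theta_x\Bigr\|_{C^t}\le C_t\qquad\text{if }t>0\text{ and }|\zeta_x|\le1,
\end{equation}
where $C_t$ depends only on $t$ and $X$.

\subsection{Perturbing the weight}\label{weight}

We prove Theorem~\ref{thmA}. We have $\uQ_{r-1}>0$ on the open dense set of weights that do not vanish on a given periodic orbit. Fix such a $g$. By Lemma~\ref{baire} and (\ref{BT}), for (1) and (2) it suffices to show that each $\rho<\uQ_{r-1}$ is both a trace rate and a correlation rate at $g$. The last assertion then follows, because adding a small disc centred on the boundary of a disc strictly increases the conformal radius.

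The functions $t\mapsto\sup_\mu\{F(\mu)-t\chi^\pm_{\max}(\mu)\}$ are continuous, strictly decreasing, and equal at $t=0$. So the minimum defining $\uQ_{r-1}$ is attained at the pair $p+s=\alpha$ where they balance. Given a small $\epsilon>0$, choose $\mu,\nu$ with
\[
F(\mu)-p\chi^-_{\max}(\mu)>\log\uQ_{r-1}-\epsilon,\qquad F(\nu)-s\chi^+_{\max}(\nu)>\log\uQ_{r-1}-\epsilon.
\]

To deal with the zeroes of $g$, we average over constant shifts. Fix $g_*\in\GG$ equal to $1$ on $\Lambda$, put $g_t=g+tg_*$, and for small $\delta>0$ define on $\Lambda$
\[
\hat g=\exp\Bigl(\frac1{2\delta}\int_{-\delta}^\delta\log|g+t|\,dt\Bigr).
\]
This function is continuous and positive. It satisfies $\hat g\ge|g|/(2e)$ and tends to $|g|$ as $\delta\to0$. By Fatou's lemma, for small $\delta$ we have $\int\log\hat g\ge\int\log|g|-\epsilon$ for both $\mu$ and $\nu$.

Apply Proposition~\ref{marker} with $\EE=\{\log\hat g,\log J_1\}$. Choose a smooth $\varphi$ supported in $U$ and equal to $1$ on a neighbourhood $U_0$ of $o$. Since $\alpha a\chi^-=pa\chi^-+sb\chi^++O(1)$, properties (a) and (b) give, for large $n$,
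\begin{equation}\label{mass}
\varrho^\alpha\sum_{x\in P}\frac{\hat g^{(n)}(x)}{J_n(x)}\ge\bigl(e^{-C_0\epsilon}\uQ_{r-1}\bigr)^n,
\end{equation}
where $C_0$ depends only on $r$. Below, $c>0$ and $C$ do not depend on $n$.

For $x\in P$, let $I_x$ be the set of $t\in[-\delta,\delta]$ such that $|g_t|\ge n^{-2}$ on the orbit of $x$. Its complement has measure at most $2/n$. Also $\log|g_t^{(n)}(x)|\le Cn$ and $|\log\hat g^{(n)}(x)|\le Cn$. So the mean of $\log|g_t^{(n)}(x)|$ over $I_x$ is at least $\log\hat g^{(n)}(x)-C$. By Jensen's inequality, $\int_{I_x}|g_t^{(n)}(x)|\,dt\ge c\,\hat g^{(n)}(x)$. Hence there is $t=t(n)$ such that $P'=\{x\in P\mid t\in I_x\}$ satisfies
\begin{equation}\label{mass2}
S_n:=\varrho^\alpha\sum_{x\in P'}\frac{|g_t^{(n)}(x)|}{J_n(x)}\ge c\,\bigl(e^{-C_0\epsilon}\uQ_{r-1}\bigr)^n.
\end{equation}
Put
\[
g'=g_t\cdot\Bigl(1+\delta\varrho^\alpha\sum_{x\in P'}\zeta_x\theta_x\Bigr),\qquad\zeta_x=|g_t^{(n)}(x)|/g_t^{(n)}(x).
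\]
This weight is real if $g$ and $g_*$ are. By (\ref{bump}), both $g_t$ and $g'$ are $O(\delta)$-close to $g$ in $\GG$, uniformly in $n$.

By (d), the traces of $g'$ and $g_t$ agree for $m<n$, and
\[
\tr_n(g')-\tr_n(g_t)=n\delta\varrho^\alpha\sum_{x\in P'}\frac{|g_t^{(n)}(x)|}{|\det(\id-DT^n(x))|}\ge cS_n.
\]

Next consider an orbit segment $y,\dots,T^my$ with $m\le n$ and both ends in $U$. If $T^jy\in B'_x$ for some $0\le j\le m$, then (c) forces $j\ge a$ and $m-j\ge b$. Thus $m=n$ and $j=a$. So the numbers $c_m(\varphi)$ of $g'$ and $g_t$ agree for $m<n$, and for $m=n$ they differ by
\[
\delta\varrho^\alpha\sum_{x\in P'}\zeta_x\int\theta_x(T^ay)\,g_t^{(n)}(y)\,dy.
\]
Now $g_t$ is H\"older and $|g_t|\ge n^{-2}$ on the orbit of $x$. Hence $g_t^{(n)}(y)=(1+o(1))\,g_t^{(n)}(x)$ uniformly on $T^{-a}B'_x$. By (f), the real part of the difference is at least $c\,e^{-(d+2)\epsilon n}S_n$. Since $\epsilon$ and $\delta$ are arbitrarily small, (\ref{mass2}) completes the proof. \qed

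\subsection{Perturbing the map}

We prove Theorem~\ref{thmB}. Take $\UU$ so small that the basic sets of its elements lie in the interior of $K$ and are all topologically conjugate. Fix $T\in\UU$. Again we show that each $\rho<Q_{r-1}=\uQ_{r-1}$ is a trace rate and a correlation rate.

Choose $\mu,\nu$ as above and take $\EE=\{\log J_1\}$, so that (\ref{mass}) holds with $\hat g=1$. Choose $\varphi\ge0$ supported in $U$, with $\varphi(o)>0$ and $d\varphi(o)|_{E^u}\ne0$, and let $U_0$ be small. We work in a fixed finite atlas.

\emph{Traces.} Let $\theta$ be a bump function on the unit ball with $\theta(0)=1$, and let $\Pi_x$ be the projection onto $E^u(x)$ along $E^s(x)$. Near each $x\in P$ put
\[
T'(y)=T(y)+\delta\varrho^\alpha\,\theta\bigl((y-x)/\varrho\bigr)\,DT(x)\Pi_x(y-x),
\]
and put $T'=T$ elsewhere. Then $T'$ is $O(\delta)$-close to $T$ in $C^r$. By (d), every periodic orbit of $T|_\Lambda$ of period at most $n$ is an orbit of $T'$. By conjugacy, $T'$ has no others in its basic set. The multipliers change only on the orbits of $P$, where the unstable one is multiplied by $1+\delta\varrho^\alpha$. So the traces agree for $m<n$, and
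\[
\tr_n(T)-\tr_n(T')\ge c\varrho^\alpha\sum_{x\in P}J_n(x)^{-1}.
\]

\emph{Correlations.} This time put $T'=T+\delta\varrho^{r}\theta_xe_x$ near $x\in P$, where $e_x\in E^u(Tx)$ is a unit vector. By (\ref{bump}), $T'$ is $O(\delta)$-close to $T$ in $C^r$. Since $\varrho^r=o(\varrho)$, property (e) shows that the segment from $Tz$ to $T'z$ lies in $TB'_x$ for $z\in\supp\,\theta_x$. By (d), a $T'$-orbit that enters $\supp\,\theta_x$ lies in $T^iB'_x$ after $i\le n$ further steps. The argument of Subsection~\ref{weight} therefore shows that the numbers $c_m(\varphi)$ agree for $m<n$, and that for $m=n$ they differ by
\[
\sum_{x\in P}\int_{T^{-a}B'_x}\varphi(y)\bigl[\varphi(T^{b-1}T'z)-\varphi(T^bz)\bigr]dy,\qquad z=T^ay.
\]
The image of the segment under $T^{b-1}$ is a curve in $U_0$ of length at least $c\varrho^r\theta_x(z)e^{-\epsilon n}J_b(x)$. Its oriented tangent direction is close to that of $DT^{b-1}e_x$. Choose the sign of $e_x$ so that $\varphi$ increases along this direction. Then the bracket is at least a constant times that length. As $d=2$, we have $\int\log J_1\,d\nu=\chi^+$, so (b) gives $\varrho J_b(x)\ge ce^{-6\epsilon n}$. By (f), the difference is at least
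\[
c\,e^{-(d+9)\epsilon n}\varrho^\alpha\sum_{x\in P}J_n(x)^{-1}.
\]
In both cases (\ref{mass}) and Lemma~\ref{baire} finish the proof. \qed

\section{A space of anisotropic distributions for fibred horseshoes}\label{sec:space}

In this section we prove Theorem~\ref{thmC}(1). Fix $\rho>\rho_*$ and $s'$ with $s<s'<\beta-p$. From now on we compute $\gamma_w$, $\kappa_n$ and $\tau_n$ with $|g|+\eta$ in place of $|g|$. Since $\kappa$ and $\tau$ are infima of continuous functions of $\eta$, for small $\eta>0$ we have $\kappa_n,\tau_n\le C\rho^n$. All these quantities are $1$ for the empty word and for $n=0$. Constants $C$ do not depend on $n$, while constants $C_n$ may.

\subsection{Definition of the space}

Let $\FF$ be the set of maps $f:D^u\to D^s$ with Lipschitz constant at most $\ell$. It is compact for the uniform distance $|f-f'|$. For large $\ell$ it is preserved by the graph transforms $\Gamma_wf(y)=\sigma_w(f(h_wy),y)$. These satisfy
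\[
\Gamma_{vw}=\Gamma_w\Gamma_v,\qquad|\Gamma_wf-\Gamma_wf'|\le\lambda_w|f-f'|.
\]
For $u\in C^\beta(V)$ put $u_f(y)=u(f(y),y)$, extended by zero to $\real^k$. With $H^t=H^t(\real^k)$ the Sobolev space, set
\[
\|u\|=\sup_f\|u_f\|_{H^{-s}}+\sup_{f\ne f'}\frac{\|u_f-u_{f'}\|_{H^{-s}}}{|f-f'|^p},\qquad
\|u\|'=\sup_f\|u_f\|_{H^{-s'}}.
\]
Let $\BB$ be the completion of $C^\beta(V)$ for $\|\cdot\|$. Its elements are H\"older maps $f\mapsto u_f$ from $\FF$ to $H^{-s}$. Note that $\|u\|\le C\|u\|_{C^p}$. Let $\BB_g$ be the closure of the functions supported in $\supp\,g$.

\begin{lemma}\label{space}
{\rm (1)} The space $\BB$ embeds continuously in the distributions, and
\begin{equation}\label{pair}
|\langle u,\Psi\rangle|\le\|u\|\int_{D^s}\|\Psi(x,\cdot)\|_{H^s}\,dx.
\end{equation}
{\rm (2)} The unit ball of $\BB$ is totally bounded for $\|\cdot\|'$.

\noindent{\rm (3)} The mollifications of any $u\in\BB_g$ converge to $u$ in $\BB$.
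\end{lemma}

\begin{proof}
Constant maps $f$ give (\ref{pair}). So $u\in\BB$ acts continuously on $C^{s'}$ test functions, a class preserved by the change of chart. If $u$ vanishes on smooth test functions, it vanishes on Lipschitz ones. For $f$ with values in $\mathrm{int}\,D^s$, smooth $\psi$, and smooth $\theta$ supported near $0$, we have
\[
\int\theta(e)\langle u_{f+e},\psi\rangle\,de=\bigl\langle u,\ \theta(x-f(y))\psi(y)\bigr\rangle=0.
\]
Hence $u_f=0$ for a dense set of $f$, and $u=0$. This proves (1). Claim (2) follows from the theorems of Rellich and Arzel\`a--Ascoli.

For (3), let $P^s,P^u$ be the nearest-point projections onto $D^s,D^u$. Let $u$ be supported in $\supp\,g$, and let $v$ be its translate by a small vector $(e,e')$. Then $v_f$ is a translate of $u_{\tilde f}$, where $\tilde f(y)=P^s(f(P^u(y+e'))-e)$. The map $f\mapsto\tilde f$ preserves $\FF$ and does not increase distances, so $\|v\|\le\|u\|$. Thus mollification has norm at most $1$ on $\BB_g$. It converges on $C^\beta$ functions, which are dense.
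\end{proof}

\subsection{Estimates on test functions}

Put $A_w(x,y)=g^{(n)}(x,h_wy)\,|\det Dh_w(y)|$. It vanishes near $\partial R$, and it vanishes unless $y$ lies in a compact set $K^u\subset\mathrm{int}\,D^u$ independent of $w$. For some $\lambda<1$, the map $(x,y)\mapsto T^l(x,h_wy)$ has Lipschitz constant at most $C(\lambda^l+\lambda^{n-l})$ for $0\le l\le n$. This gives bounded distortion for $\det Dh_w$ and for $(|g|+\eta)^{(n)}$. Expanding the difference of two products, we also get
\begin{equation}\label{dist}
\|A_w\|_{C^\beta}\le C\gamma_wj_w.
\end{equation}
Let $A_{w,f}(y)=A_w(f(h_wy),y)$. A change of variables gives
\begin{equation}\label{formula}
\langle(\LL^nu)_f,\psi\rangle=\sum_{|w|=n}\langle u_{\Gamma_wf},\,A_{w,f}\cdot\psi\circ h_w\rangle.
\end{equation}
By (\ref{dist}) and interpolation between $C^0$ and $C^\beta$,
\begin{equation}\label{dist2}
\|A_{w,f}\|_{C^{\beta}}\le C\gamma_wj_w,\qquad\|A_{w,f}-A_{w,f'}\|_{C^{\beta-p}}\le C\gamma_wj_w|f-f'|^p.
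\end{equation}
Call a family of functions $(G_w)_{|w|=n}$ \emph{normalised} if $\supp\,G_w\subset K^u$ and $\|G_w\|_{C^{\beta-p}}\le\gamma_wj_w$.

For $0<t<1$ we use the seminorm
\[
[\psi]_t^2=\iint\frac{|\psi(y)-\psi(y')|^2}{|y-y'|^{k+2t}}\,dy\,dy'=c_t\int|\xi|^{2t}|\widehat\psi(\xi)|^2d\xi.
\]
Let $\mathbf m=(m_i)$ be a vector-valued $C^{\beta-p}$ function and $t<\beta-p$. The product rule for differences gives
\begin{align}
\sum_i[m_i\psi]_t^2&\le2\sup|\mathbf m|^2\,[\psi]_t^2+C\|\mathbf m\|_{C^{\beta-p}}^2\|\psi\|_{L^2}^2,\label{loc1}\\
[\psi]_t^2&\le4\sum_i[m_i\psi]_t^2+C\|\mathbf m\|_{C^{\beta-p}}^2\|\psi\|_{L^2}^2\quad\text{if $|\mathbf m|=1$ on $\supp\,\psi$.}\label{loc2}
\end{align}

\begin{lemma}\label{easy}
For $t\in\{s,s'\}$ and every normalised family,
\[
\sum_{|w|=n}\frac{\|G_w\cdot\psi\circ h_w\|_{H^t}^2}{\gamma_w^2j_w}\le C\|\psi\|_{H^t}^2.
\]
\end{lemma}

\begin{proof}
Fix $\chi\in C_0^\infty(\mathrm{int}\,D^u)$ equal to $1$ on $K^u$. The $h_w$ are contractions with disjoint images and bounded distortion. So the map $\psi\mapsto(j_w^{1/2}\chi\cdot\psi\circ h_w)_w$ is bounded from $H^t$ to $\ell^2(H^t)$ for $t=0$ and $t=1$, uniformly in $n$. Interpolate, and then multiply by $G_w$ using (\ref{loc1}).
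\end{proof}

The next lemma uses the orthogonality between branches. Write $w\succ v$ if $v$ is a suffix of $w$.

\begin{lemma}\label{trans}
For $0\le m\le n$ and every normalised family,
\[
\sum_{|v|=m}\frac1{\gamma_v^2j_v}\Bigl\|\sum_{w\succ v}G_w\cdot\psi\circ h_w\Bigr\|_{H^s}^2\le C\tau_{n-m}^2\|\psi\|_{H^s}^2+C_n\|\psi\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}
Cover $K^u$ by finitely many cubes $O_l\subset D^u$ with centres $y_l$, and put $D_{wl}=Dh_w(y_l)$. Take the cubes so small, depending on $n$, that $\|Dh_w(y)D_{wl}^{-1}-\id\|\le1/2$ on $O_l$ for all $w$. Then $h_w\circ D_{wl}^{-1}-\id$ is $\frac12$-Lipschitz on $D_{wl}O_l$. By Kirszbraun's theorem, $h_w\circ D_{wl}^{-1}$ extends to a $2$-bilipschitz homeomorphism of $\real^k$.

Take $\theta_l\in C_0^\infty(O_l)$ with $\sum\theta_l^2=1$ on $K^u$, and put
\[
\phi_{wl}=\theta_lG_w\cdot\psi\circ h_w,\qquad m_{wl}=\frac{(\theta_lG_w)\circ h_w^{-1}}{\gamma_wj_w}.
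\]
A linear change of variables, followed by the bilipschitz one, gives
\[
c_s\int|D_{wl}^{-tr}\xi|^{2s}|\widehat\phi_{wl}|^2d\xi=\frac{[\phi_{wl}\circ D_{wl}^{-1}]_s^2}{|\det D_{wl}|}\le C\gamma_w^2j_w\,[m_{wl}\psi]_s^2.
\]
For $w=w'v$ we have $Dh_w^{-tr}=(Dh_{w'}^{-tr}\circ h_v)\,Dh_v^{-tr}$ and $|Dh_v^{-tr}\xi|\ge|\xi|$. Hence
\[
\sum_{w\succ v}\gamma_w^2j_w\frac{|\xi|^{2s}}{|D_{wl}^{-tr}\xi|^{2s}}\le\gamma_v^2j_v\,\tau_{n-m}^2\qquad\text{for all }\xi\ne0.
\]
The Cauchy--Schwarz inequality in $w$, applied at each frequency $\xi$, now yields
\[
\Bigl[\sum_{w\succ v}\phi_{wl}\Bigr]_s^2\le C\gamma_v^2j_v\,\tau_{n-m}^2\sum_{w\succ v}[m_{wl}\psi]_s^2.
\]
Divide by $\gamma_v^2j_v$ and sum over $v$ and $l$. On the left apply (\ref{loc2}). On the right apply (\ref{loc1}), noting that $\sum_{w,l}|m_{wl}|^2\le1$ because the images of the $h_w$ are disjoint. All $L^2$ terms are bounded by $C_n\|\psi\|_{L^2}^2$.
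\end{proof}

\subsection{The essential spectral radius}

For a normalised family, $f\in\FF$ and $u\in C^\beta(V)$, put $S(\psi)=\sum_w\langle u_{\Gamma_wf},G_w\cdot\psi\circ h_w\rangle$. We claim that
\begin{equation}\label{S}
|S(\psi)|\le\bigl(Cn\rho^n\|u\|+C_n\|u\|'\bigr)\|\psi\|_{H^s}.
\end{equation}
Let $v^-$ be the word $v$ without its first letter. Put $U_\emptyset=u_0$ and $U_v=u_{\Gamma_v0}-u_{\Gamma_{v^-}0}$, where $0\in\FF$ is the zero map. Then
\[
u_{\Gamma_wf}=(u_{\Gamma_wf}-u_{\Gamma_w0})+\sum_{v:\,w\succ v}U_v.
\]
The first term has $H^{-s}$ norm at most $C\lambda_w^p\|u\|$. By Cauchy--Schwarz and Lemma~\ref{easy}, it contributes at most $C\kappa_n\|u\|\|\psi\|_{H^s}$ to $S(\psi)$.

Since $\Gamma_v0=\Gamma_{v^-}(\Gamma_{v_1}0)$, we have $\|U_v\|_{H^{-s}}\le C\lambda_{v^-}^p\|u\|$. So, for $m\ge1$,
\[
\sum_{|v|=m}\gamma_v^2j_v\|U_v\|_{H^{-s}}^2\le C\kappa_{m-1}^2\|u\|^2\le C\rho^{2m}\|u\|^2.
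\]
The last bound also holds for $m=0$. Apply Cauchy--Schwarz and Lemma~\ref{trans} for each $m$, and sum over $m$. We obtain
\[
|S(\psi)|\le\|u\|\bigl(Cn\rho^n\|\psi\|_{H^s}+C_n\|\psi\|_{L^2}\bigr).
\]
Split $\psi=\psi_0+\psi_1$ into the frequencies below and above $\Xi$, where $C_n\Xi^{-s}\le\rho^n$. The last estimate gives $|S(\psi_1)|\le Cn\rho^n\|u\|\|\psi\|_{H^s}$. Lemma~\ref{easy} with $t=s'$ gives $|S(\psi_0)|\le C_n\|u\|'\|\psi_0\|_{H^{s'}}\le C'_n\|u\|'\|\psi\|_{H^s}$. This proves (\ref{S}).

By (\ref{formula}) and (\ref{dist2}), estimate (\ref{S}) bounds $\|(\LL^nu)_f\|_{H^{-s}}$. For two leaves, $\langle(\LL^nu)_f-(\LL^nu)_{f'},\psi\rangle$ equals
\[
\sum_w\langle u_{\Gamma_wf},(A_{w,f}-A_{w,f'})\,\psi\circ h_w\rangle+\sum_w\langle u_{\Gamma_wf}-u_{\Gamma_wf'},A_{w,f'}\,\psi\circ h_w\rangle.
\]
After division by $C|f-f'|^p$, the first sum is again of the form $S(\psi)$. By Lemma~\ref{easy}, the second is at most $C\kappa_n|f-f'|^p\|u\|\|\psi\|_{H^s}$. Therefore
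\[
\|\LL^nu\|\le Cn\rho^n\|u\|+C_n\|u\|'.
\]
In particular $\LL$ is bounded on $\BB$, with range in $\BB_g$. Hennion's theorem \cite{He} says that such an inequality, together with Lemma~\ref{space}(2), bounds the essential spectral radius by $\liminf(Cn\rho^n)^{1/n}=\rho$. Since $\BB$ does not depend on $\rho$, Theorem~\ref{thmC}(1) follows. \qed

\section{Dynamical determinants: End of the proof of Theorem~\ref{thmC}}\label{sec:det}

Take $\rho_*<\rho<Q^{0,0}<Q$, put $\rho_1=Q^{1-\vartheta}\rho^\vartheta$, and let $\rho_2>\rho_1$. We may assume that no eigenvalue has modulus $\rho$ or $\rho_2$. Let $\Pi$ and $\Pi'$ be the spectral projectors for the eigenvalues of modulus larger than $\rho$ and $\rho_2$ respectively. It suffices to prove
\begin{equation}\label{goal}
\tr_n=\Tr(\LL^n\Pi')+O(\rho_2^n).
\end{equation}
Indeed, $d_\LL(z)/\det(\id-z\LL\Pi')$ is then holomorphic and nonzero for $|z|<1/\rho_2$.

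The growth rate of $\sum_{|w|=n}\gamma_wj_w$ is the value of $Q^{0,0}$ for the weight $|g|+\eta$. It tends to $Q^{0,0}$ as $\eta\to0$, by \cite[Lemmas 3.4 and 3.5]{BT}. So we may assume that this sum is $O(Q^n)$.

\subsection{Smoothed traces}

Let $\phi_\epsilon$ be an even mollifier on $\real^d$ at scale $\epsilon$, and put $\phi_{\epsilon,z}=\phi_\epsilon(\cdot-z)$. Let $K_1\subset\mathrm{int}\,V$ be a compact neighbourhood of $\supp\,g$. For small $\epsilon$ and a bounded operator $\MM$ on $\BB$, set
\[
t_\epsilon(\MM)=\int_{K_1}\langle\MM\phi_{\epsilon,z},\phi_{\epsilon,z}\rangle\,dz.
\]
Bounding $H^{-s}$ norms by $L^2$ norms, we find $\|\phi_{\epsilon,z}\|\le C\epsilon^{-d+k/2-p}$. The integral in (\ref{pair}) for $\Psi=\phi_{\epsilon,z}$ is at most $C\epsilon^{-k/2-s}$. Hence
\begin{equation}\label{t1}
|t_\epsilon(\MM)|\le C\epsilon^{-d-\beta}\|\MM\|.
\end{equation}
If $\MM=v\otimes v^*$ with $v\in\BB_g$, then $t_\epsilon(\MM)=v^*(\phi_\epsilon*\phi_\epsilon*v)$. By Lemma~\ref{space}(3),
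\begin{equation}\label{t2}
\lim_{\epsilon\to0}t_\epsilon(\MM)=\Tr\,\MM\qquad\text{if $\MM$ has finite rank and range in $\BB_g$.}
\end{equation}

Next, put $\Phi_w(x,y)=(\sigma_w(x,y)-x,\ y-h_wy)$. Then
\[
t_\epsilon(\LL^n)=\int g^{(n)}(z)\,(\phi_\epsilon*\phi_\epsilon)(T^nz-z)\,dz=\sum_{|w|=n}\int_RA_w\cdot(\phi_\epsilon*\phi_\epsilon)\circ\Phi_w.
\]
The maps $\Phi_w$ are triangular and uniformly bilipschitz. Their Jacobians
\[
\Delta_w=|\det(\id-\partial_x\sigma_w)\det(\id-Dh_w)|
\]
are bounded below. They are bounded in $C^\beta$, since $\partial_x\sigma_w$ and $Dh_w$ have H\"older constants $O(n\lambda^n)$. By (\ref{dist}), the function $(A_w/\Delta_w)\circ\Phi_w^{-1}$, extended by zero, has $C^\beta$ norm at most $C\gamma_wj_w$. Its value at $0$ is the term of $\tr_n$ given by the fixed point of $T^n$ in $V_w$. Therefore
\begin{equation}\label{t3}
|t_\epsilon(\LL^n)-\tr_n|\le C\epsilon^\beta Q^n.
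\end{equation}

\subsection{Identification of the zeroes}

Let $t_n$ denote $t_\epsilon$ for $\epsilon=(\rho/Q)^{n/(d+2\beta)}$. With this choice $\epsilon^\beta Q^n=\epsilon^{-d-\beta}\rho^n=\rho_1^n$. Let $D$ be the rank of $\Pi$. From (\ref{t1}), (\ref{t3}) and $\|\LL^n(\id-\Pi)\|\le C\rho^n$, we get
\begin{equation}\label{t4}
\tr_{n+j}=t_n(\LL^{n+j}\Pi)+O(\rho_1^n)\qquad\text{for }0\le j\le D.
\end{equation}
Let $\cA$ be the algebra spanned by the $\LL^j\Pi$ with $0\le j<D$. It contains the operators $\LL^{-j}\Pi'$, whose norms are $O(\rho_2^{-j})$. Comparing (\ref{t4}) for $n$ and $n+1$, we obtain
\[
|(t_{n+1}-t_n)(\LL^{n+1}\MM)|\le C\rho_1^n\|\MM\|\qquad\text{for }\MM\in\cA.
\]
Take $\MM=\LL^{m-n-1}\Pi'$ and sum over $n\ge m$. By (\ref{t2}),
\[
|\Tr(\LL^m\Pi')-t_m(\LL^m\Pi')|\le C\sum_{n\ge m}\rho_1^n\rho_2^{m-n}\le C\rho_1^m.
\]
By (\ref{t2}) again, the $t_m$ are uniformly bounded on $\cA$, so $t_m(\LL^m(\Pi-\Pi'))=O(\rho_2^m)$. Together with (\ref{t4}) for $j=0$, this proves (\ref{goal}). \qed

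\section{Open sets beyond Kitaev's radius: Proof of Theorem~\ref{thmD}}\label{sec:ex}

\subsection{An affine model}

The model is an invertible relative of the skew products in \cite{AGT}. Let $k=d-1\ge2$ and write $y=(y_1,y')\in\real\times\real^{k-1}$. Take $a\in[1/3,1)$, an integer $M\ge2$, and $c=(1-a)/(2k)$. Cut $[-1,1]^{k-1}$ into $N=M^{k-1}$ equal cubes, with centres $b_i$. Take $t_i\in[-c,c]$, distinct points $e_i\in(-1,1)$, and a small $\lambda>0$. Set
\begin{equation}\label{model}
h_i(y)=\Bigl(ay_1+c\,b_i\cdot y'+t_i,\ \frac aMy'+b_i\Bigr),\qquad\sigma_i(x,y)=\lambda x+e_i.
\end{equation}
The $h_i$ are contractions with disjoint images in $\mathrm{int}\,D^u$.

Choose disjoint smooth convex closed neighbourhoods $\widehat V_i$ of the sets $V_i=D^s\times h_i(D^u)$, independently of $\lambda$. On $\widehat V_i$ put $T(x,y)=(\lambda x+e_i,h_i^{-1}y)$. For small $\lambda$ these are orientation-preserving embeddings of discs with disjoint images. By the disc theorem they extend to a compactly supported diffeomorphism of $\real^d$, and hence to a $C^\infty$ diffeomorphism of $X$. This is a fibred horseshoe.

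\begin{lemma}\label{affine}
If $0<s<1/2$, then $\kappa\le\lambda^p\sup|g|$ and $\tau\le M^{-s}\sup|g|$.
\end{lemma}

\begin{proof}
We have $j_w=a^{kn}N^{-n}\le N^{-n}$, which gives the bound on $\kappa$. Next,
\[
Dh_i^{-tr}\xi=\Bigl(\frac{\xi_1}a,\ \frac Ma\bigl(\xi'-\frac ca\xi_1b_i\bigr)\Bigr).
\]
By induction, for $|\xi|=1$,
\[
|Dh_w^{-tr}\xi|\ge\max\{1,|Z_w|\},\qquad Z_w=M^n\Bigl(\xi'-\frac ca\xi_1b_w\Bigr),\quad b_w=\sum_{l=0}^{n-1}M^{-l}b_{w_{n-l}}.
\]
The points $b_w$ run once through the centres of the $N^n$ equal subcubes of $[-1,1]^{k-1}$. If $|\xi_1|\le1/2$, then $|Z_w|\ge M^n/2$, because $c/a\le1/k$. If $|\xi_1|\ge1/2$, the first coordinate of $Z_w$ is equidistributed on an arithmetic progression with $M^n$ terms and step at least $c$. Since $2s<1$, in both cases the mean of $\min\{1,|Z_w|^{-2s}\}$ over $w$ is at most $CM^{-2sn}$.
\end{proof}

\subsection{Perturbations of the model}

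\begin{lemma}\label{robust}
Let $\lambda$ be small. Every $T'$ that is $C^3$-close to $T$ is a $C^2$ fibred horseshoe, in a chart that is $C^2$-close to the identity. Its data $h'_i,\sigma'_i$ are $C^1$-close to $h_i,\sigma_i$.
\end{lemma}

\begin{proof}
Choose smooth $\chi_i$ supported in $\widehat V_i$ and equal to $1$ near $V_i$, independently of $\lambda$. A map $S:\real^d\to\real^k$ defines the line field spanned by $(1,S)$. Let $T'^*S$ be the slope of its pull-back, and consider
\[
S\longmapsto\sum_i\chi_i\cdot T'^*S
\]
on the unit ball of the space of maps with bounded $C^2$ norm. For $T'=T$ we have $T^*S=\lambda\,Dh_i\,(S\circ T)$, so this map is linear with norm $O(\lambda)$. In general $T'^*S(z)$ is a fractional linear function of $S(T'z)$, whose coefficients are $C^2$-close to those for $T$. So for small $\lambda$ and $T'$ close to $T$, the map is a contraction that moves $0$ very little. Its fixed point $S$ is compactly supported and $C^2$-small, and the corresponding line field is $T'$-invariant near $\bigcup V_i$.

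Solve $\partial_xY=S(x,Y)$ with $Y(0,y)=y$, and put $H(x,y)=(x,Y(x,y))$. This $C^2$ diffeomorphism is close to the identity. The map $H^{-1}T'H$ preserves the direction $\partial_x$ on a convex neighbourhood of each $V_i$. There its second component depends only on $y$ and is $C^1$-close to $h_i^{-1}$. Its inverse on $D^u$ is $h'_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Take for $V$ a compact neighbourhood of $\Lambda$ in the interior of $\bigcup V_i$, so that it lies inside the horseshoe domain of every nearby $T'$. Choose $K$, and take $g_0\in\GG$ with $|g_0|\le1$ and $g_0=1$ near $\Lambda$.

For the model, every ergodic measure has the exponents
\[
\chi^+_{\min}=\log(1/a),\qquad\chi^+_{\max}=\log(M/a),\qquad\chi^-_{\min}=\chi^-_{\max}=\log(1/\lambda).
\]
Define $p_0,s_0>0$ by $p_0+s_0=\alpha$ and $\lambda^{p_0}=(a/M)^{s_0}$. Then, at $(T,g_0)$,
\[
Q^{0,0}=a^k,\qquad Q_{r-1}\ge a^{k+\alpha},\qquad\uQ_{r-1}=a^{k+s_0}M^{-s_0}.
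\]
The derivative is block triangular with constant scalar diagonal blocks. So these exponents are the uniform growth rates on the three bundles of a dominated splitting. They therefore change little under $C^1$ perturbation, uniformly in the measure. With structural stability, this shows that $Q^{0,0}$, $Q_{r-1}$ and $\uQ_{r-1}$ are continuous at $(T,g_0)$. By Lemma~\ref{robust}, Theorem~\ref{thmC} applies to all nearby pairs, with $\beta=\min\{\alpha,1/2\}$. Each $\kappa_n$ and $\tau_n$ is continuous at $(T,g_0)$, so $\rho_*$ is upper semicontinuous there.

Choose $a$ so that $a^{k+\alpha}>1/(1+\epsilon)$. This gives (1). For (2), take $p=s=\beta/3$, then $M$ large, and then $\lambda\le1/M$ small. By Lemma~\ref{affine}, $\rho_*\le M^{-\beta/3}$ at $(T,g_0)$, and Theorem~\ref{thmC} gives (2) near this pair.

If $r\le3/2$, then $\beta=\alpha$ and we may let $(p,s)$ increase to $(p_0,s_0)$. The bound of Lemma~\ref{affine} tends to $M^{-s_0}=a^{-k-s_0}\uQ_{r-1}<(1+\epsilon)\uQ_{r-1}$. This gives (3).
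\end{proof}

\appendix

\section{The determinant may stop before the spectrum}\label{app}

For conformal basic sets and generic weights, Theorem~\ref{thmA} says that $d_\LL$ extends exactly to the disc of radius $1/\ress$. This can fail without conformality. The proof uses random translations, as in Falconer's work on self-affine sets \cite{Fa}.

\begin{proposition}
Let $d\ge3$ and $1<r\le3/2$. There are a $C^\infty$ fibred horseshoe and a nonempty open subset of $\GG$ such that, for generic $g$ in this set, $d_\LL$ has no meromorphic extension to $\{|z|<1/\ress\}$.
\end{proposition}

\begin{proof}
In (\ref{model}) take $a=1/3$ and $M>81$, and let the $t_i$ be independent and uniform in $[-c,c]$. Put $q=1-1/(2k)$, $m=\lceil qn\rceil$ and $\varrho=(3M)^{-m}$.

Consider two distinct itineraries $\omega,\omega'$ of period at most $n$. They first differ at some index $0\le j<2n$. The $y'$-coordinates of the corresponding points do not depend on the $t_i$, and they differ by at least $(3M)^{-j-1}$. So the points can be closer than $\varrho$ only if $j\ge m$. For given $\omega$, this leaves at most $nN^{n-m}$ choices of $\omega'$. The difference of the $y_1$-coordinates is affine in $t_{\omega_j}$, with slope at least $3^{-j}-\sum_{l>j}3^{-l}\ge9^{-n}/2$. Hence the probability that a given fixed point of $T^n$ is closer than $\varrho$ to another point of period at most $n$ is bounded by
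\[
CnN^{n-m}9^n\varrho\le Cn\bigl(9/\sqrt M\bigr)^n.
\]
This is summable. So we can fix the $t_i$ such that the proportion of such fixed points tends to $0$. For large $n$ there is then a set $P$ of at least $N^n/(2n)$ points of least period $n$, on distinct orbits, each at distance at least $\varrho$ from all other points of $\Lambda$ of period at most $n$.

Consider the open set of weights with $\sup|g|<2$ and $\inf_\Lambda|g|>1/2$. Multiply such a $g$ by $1+\delta\varrho^\alpha\sum_{x\in P}\zeta_x\theta(3(\cdot-x)/\varrho)$, where $\theta$ is a bump function on the unit ball with $\theta(0)=1$, and $\zeta_x=|g^{(n)}(x)|/g^{(n)}(x)$. This changes $g$ by $O(\delta)$ in $\GG$. It leaves the traces of order less than $n$ unchanged, and increases $\tr_n$ by at least a constant times $\varrho^\alpha(3^{-k}/2)^n$. So every number below $\frac123^{-k}(3M)^{-q\alpha}$ is a trace rate.

On the other hand, fix $s\in(q\alpha,\alpha)$ and $0<p<\alpha-s$. For small $\lambda$, Lemma~\ref{affine} and Theorem~\ref{thmC} give $\ress\le\rho_*\le2M^{-s}$. For large $M$ this is smaller than some trace rate, and Lemma~\ref{baire}(1) concludes the proof.
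\end{proof}

\end{document}
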